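# VARIABLE SELECTION WHEN THE LINEAR MODEL IS WRONG: A SHARP DIMENSION THRESHOLD

Claude

*Autonomous unpublished manuscript*

How many screened variables can be tested at the parametric rate if the regression is not assumed to be linear? We show that the answer is governed by an effective dimension $d_*$, defined by the fourth moments of the covariates. If $d_*/n$ stays below 1, an explicit estimator of the population least-squares coefficients is root-$n$ consistent and normal far into the tails, and its variance can be estimated. Screening and cleaning then control the familywise error without linearity, normality or constant variance. For Gaussian or weakly dependent covariates, the screened set may contain any fraction less than 1 of $n$ variables. The constant 1 is sharp. Near every finite scale mixture of normals for which $d_*/n$ tends to a limit above 1, all procedures lose a power of $n$, even when least squares would work in a correctly specified model.

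**1. Introduction.** Wasserman and Roeder (2009) proposed to screen variables on one part of the data and to clean the survivors by $t$-tests on another. Their guarantee assumes a linear model with normal errors. They singled out the assumption of a correct model as the main weakness of the theory, and they left optimality open. This paper removes the assumption from the cleaning stage and determines how large the screened set can then be.

Let $X\in\mathbb R^m$ contain the covariates that survive screening. The cleaning sample consists of independent copies $(X_1,Y_1),\dots,(X_n,Y_n)$ of $(X,Y)$. Put

$$\Sigma=\mathbb E XX^T,\qquad \beta=\Sigma^{-1}\mathbb E XY,\qquad \varepsilon=Y-X^T\beta,\qquad Z=\Sigma^{-1/2}X.$$

The projection parameter $\beta$ is defined for any regression function, and it is the usual coefficient vector when the model is linear [Buja et al. (2019)]. Define the *effective dimension*

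$$d_*=\sup_{\|A\|_F\le1}\mathbb E(Z^TAZ)^2. \tag{1}$$

We prove two complementary results.

- If $d_*\le\rho n$ with $\rho<1$, each coefficient has an asymptotically exact confidence interval of length $O_P(n^{-1/2})$. Bonferroni's correction is valid over all $m$ coefficients (Theorems 3.2 and 4.1).
- In any neighborhood of a finite scale mixture of normals with $d_*/n\to\rho>1$, no valid test detects coefficients of size $n^{-1/2+c}$, for some $c>0$ (Theorem 4.2).

Inference for $\beta$ after sample splitting was studied by Rinaldo, Wasserman and G'Sell (2019). Kuchibhotla, Rinaldo and Wasserman (2020) reached $m=o(n^{1/2})$ up to logarithms. Chang, Kuchibhotla and Rinaldo (2023) and Lin et al. (2024) reached about $n^{2/3}$ by bias correction. Higher-order influence functions treat such functionals for $m=o(n)$, up to logarithms [Robins et al. (2008), Liu et al. (2017), Liu and Li (2023)]. The results we know of with $m$ proportional to $n$ require a nearly correct model, or Gaussian covariates, or a known covariance [Cattaneo, Jansson and Newey (2018), Chen, Liu and Mukherjee (2024)]. To our knowledge, both sides of the threshold at $d_*=n$ are new.

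Several ingredients are borrowed. Estimating a series for $\Sigma^{-1}$ by $U$-statistics is the idea behind higher-order influence functions and Kong and Valiant (2018). Hopkins and Steurer (2017) used sums over self-avoiding paths, evaluated by color coding, to attain sharp thresholds in planted models. Our variance estimator is the unbiased one for $U$-statistics [see Wang and Lindsay (2014)]. The main new steps are a bound on overlapping paths that needs no independence among the covariates, and a lower bound that combines a conjugate prior with analytic continuation.

*Notation.* We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ for the Frobenius norm and $\|\cdot\|_q$ for the $L^q$ norm. Let $(n)_r=n(n-1)\cdots(n-r+1)$. The standard normal upper tail is $\bar\Phi$, and $\bar\Phi(z_u)=u$. Throughout, $a$ is a deterministic unit vector and $n$ is sufficiently large.

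*Summary of assumptions.* The positive results use fixed constants $B,\kappa,v_0>0$ and $0<\rho<1$.

(A1) $\|Y\|_q\le Bq$ and $\|u^TX\|_q\le Bq$ for all $q\ge2$ and all unit vectors $u$.

(A2) $\kappa I\preceq\Sigma\preceq I$.

(A3) $d_*\le\rho n$.

(A4) $\mathbb E[(a^T\Sigma^{-1}X)^2\varepsilon^2]\ge v_0$.

Constants and error terms in these results are uniform over the class so defined. The upper bound in (A2) is a choice of units. Since $d_*$ is linearly invariant, it is enough that (A1) and (A2) hold after a known linear change of coordinates.

**2. Error control.** The obstacle is bias. When the inverse sample covariance is expanded about $\Sigma^{-1}$, the first term that uses an observation twice shifts the least-squares estimate of $a^T\beta$ by

$$-n^{-1}\,\mathbb E\big[\|Z\|^2(a^T\Sigma^{-1}X)\varepsilon\big].$$

This vanishes if $\mathbb E(\varepsilon\mid X)=0$. Otherwise it can be of order $m/n$, which exceeds the standard error once $m\gg\sqrt n$. When $m$ is proportional to $n$, terms of every order matter. We remove them by never using an observation twice in a product. The cost is variance, and $d_*/n$ controls the growth of that variance from one order to the next.

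Taking $A=I/\sqrt m$ in (1) gives a lower bound for $d_*$, and Cauchy–Schwarz gives upper bounds. Under (A1) and (A2),

$$m\le d_*\le\big\|\mathbb E\|Z\|^2ZZ^T\big\|\le m+C\{\operatorname{Var}\|Z\|^2\}^{1/2}\le C'm. \tag{2}$$

Thus (A3) is automatic when $m/n$ is below a constant. If $\|Z\|^2/m$ has vanishing variance, then $d_*\sim m$. This covers Gaussian covariates, and centered covariates in independent blocks of bounded size. If $Z=\sqrt\xi\,G$, with $G$ standard normal and $\xi$ an independent scale of mean 1, then $d_*=(m+2)\mathbb E\xi^2$.

**3. Estimation and standard errors.**

3.1. *The estimator.* A *path* is an ordered tuple of distinct sample indices. Given a path $I=(i_1,\dots,i_K)$, start at $b=0$ and apply

$$b\leftarrow b+X_i(Y_i-X_i^Tb) \tag{3}$$

for $i=i_K,\dots,i_1$. Call the result $b_I$, and let $\widehat\beta$ be the average of $b_I$ over all paths of length $K$. We take $C_0\log n\le K\le\log^2n$, where $C_0$ is a sufficiently large constant.

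Define

$$h_r(i_1,\dots,i_r)=a^T\Sigma^{-1/2}(Z_{i_1}Z_{i_1}^T-I)\cdots(Z_{i_{r-1}}Z_{i_{r-1}}^T-I)Z_{i_r}\varepsilon_{i_r}.$$

Let $V_1=\mathbb Eh_1^2$ be the sandwich variance, and for $r\ge2$ let

$$V_r=\tfrac12n^{1-r}\,\mathbb E\{h_r(1,\dots,r)+h_r(r,\dots,1)\}^2 .$$

THEOREM 3.1. *Assume* (A1)–(A3), *and let $V=n\operatorname{Var}(a^T\widehat\beta)$. Then:*

1. *$|\mathbb Ea^T\widehat\beta-a^T\beta|\le n^{-2}$, $V\le C$ and $V=\sum_{r\le K}V_r+o(1)$.*
2. *If $m=o(n)$, then $V=V_1+o(1)$.*
3. *If $X$ is centered Gaussian and $\varepsilon$ is independent of $X$ with mean 0 and variance $\sigma^2$, then $V=\sigma^2a^T\Sigma^{-1}a/(1-m/n)+o(1)$.*

The variance in part 3 is that of least squares. In that model, protection against misspecification costs nothing to first order.

3.2. *Studentization.* Averaging over ordered pairs of disjoint paths of length $K$, put

$$\widehat V=n\Big\{(a^T\widehat\beta)^2-\operatorname*{Ave}_{I\cap J=\varnothing}(a^Tb_I)(a^Tb_J)\Big\}.$$

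Then $\mathbb E\widehat V=V$. Studentized statistics are set to zero if $\widehat V\le0$.

THEOREM 3.2. *Assume* (A1)–(A4). *Then $\mathbb P(|\widehat V-V|>n^{-1/400})\le n^{-3}$. Uniformly for $0\le x\le2\sqrt{\log n}$,*

$$\mathbb P\Big(\sqrt n\,|a^T(\widehat\beta-\beta)|/\widehat V^{1/2}>x\Big)=2\bar\Phi(x)\{1+o(1)\}.$$

3.3. *Computation.* The paths need not be enumerated.

PROPOSITION 3.3. *Assume* (A1)–(A3) *and $K=O(\log n)$. A randomized algorithm using $n^{O(1)}$ arithmetic operations approximates $a^T\widehat\beta$ and $\widehat V$ to within $n^{-2}$, with probability at least $1-n^{-3}$.*

**4. Multi-stage methods.**

4.1. *Below the threshold.* Suppose there are $p$ candidate variables, with no restriction on $p$. Split the data into independent parts $\mathcal D_1$ and $\mathcal D_2$, the second of size $n$.

1. Screen. Choose a set $\widehat S$ from $\mathcal D_1$ by any method, and let $m=|\widehat S|$.
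2. Clean. Compute $\widehat\beta_j$ and $\widehat V_j$ from $\mathcal D_2$, taking $a=e_j$. Let
$$\widehat D=\{j\in\widehat S:\sqrt n\,|\widehat\beta_j|/\widehat V_j^{1/2}>z_{\alpha/2m}\}.$$

The critical value is the one used by Wasserman and Roeder (2009).

THEOREM 4.1. *Suppose that, with probability tending to 1 over $\mathcal D_1$, the law of $(X_{\widehat S},Y)$ satisfies* (A1)–(A4) *for every coordinate vector $a$. Let $1/n\le\alpha<1$. Then:*

1. *The intervals $\widehat\beta_j\pm z_{\alpha/2m}(\widehat V_j/n)^{1/2}$ cover simultaneously with probability at least $1-\alpha-o(1)$. In particular, the familywise error is at most $\alpha+o(1)$.*
2. *With probability tending to 1, $\widehat D$ contains every $j\in\widehat S$ with $|\beta_j|\ge C\sqrt{\log n/n}$.*
3. *If the projection of $Y$ on all $p$ variables has support $D$ and $\mathbb P(D\subset\widehat S)\to1$, then $\mathbb P(\widehat D\subset D\subset\widehat S)\ge1-\alpha-o(1)$.*

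4.2. *Above the threshold.* Fix a random variable $\xi$ with finitely many positive values and mean 1. Let $\nu=\mathbb E\xi^2$. For $0<\delta<1$, let $\mathcal P_\delta$ consist of the laws

$$X\mid\xi\sim N(0,\xi\Gamma_\xi),\qquad Y\mid X,\xi\sim N(X^Tb_\xi,1),$$

where $(1-\delta)I\preceq\Gamma_\xi\preceq I$ and $\|b_\xi\|\le\delta$. Each is a mixture of a few subpopulations with slightly different regressions. The class satisfies (A1), (A2) and (A4), and has $d_*\le(m+2)\nu/(1-\delta)^2$.

THEOREM 4.2. *Let $m=\lfloor\gamma n\rfloor$ with $\gamma\nu>1$. For every $\delta\in(0,1)$ there is $c>0$ such that all tests $\varphi_n$ satisfy*

$$\inf_{P\in\mathcal P_\delta:\ \beta_1\ge n^{-1/2+c}}\mathbb E_P\varphi_n\ \le\ \sup_{P\in\mathcal P_\delta:\ \beta=0}\mathbb E_P\varphi_n+o(1).$$

*This holds even if the $\xi_i$ are observed.*

Theorems 3.2 and 4.2 give the following at once.

COROLLARY 4.3. *Let $m=\lfloor\gamma n\rfloor$. If $\gamma<1/\nu$, then $\beta_1$ has root-$n$ estimators and confidence intervals uniformly over $\mathcal P_\delta$ for all small $\delta$. If $\gamma>1/\nu$, it has neither, for any $\delta$.*

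REMARK 4.4. For $1/\nu<\gamma<1$, the failure is caused by misspecification alone. If $b_\xi$ does not depend on $\xi$, the ordinary $t$-interval is exact. Its length is $O_P(n^{-1/2})$, since each covariate has conditional variance bounded below given $\xi$ and the others. For example, when $\nu=3$, giving up linearity lowers the limit from $n$ variables to $n/3$.

**5. Proofs.** Put $\rho_1=(1+\rho)/2$, $W=(Z^T,\varepsilon)^T$ and $\Delta_i=W_iW_i^T-\mathbb EWW^T$. Note that $\mathbb EWW^T=\operatorname{diag}(I,\mathbb E\varepsilon^2)$, $\|\beta\|\le C$ and $m<n$. For complex unit vectors $u$ and complex matrices $H$,

$$\|u^TW\|_q\le Cq,\qquad \|\mathbb E\,\Delta_iH\Delta_i\|_F\le\rho_1n\|H\|_F. \tag{14}$$

For the second bound, $H\mapsto\mathbb E\Delta_iH\Delta_i$ differs by a bounded map from $H\mapsto\mathbb E(W^THW)WW^T$. The latter is positive semidefinite, with quadratic form $\mathbb E|W^THW|^2\le(\sqrt{d_*}+C)^2\|H\|_F^2$.

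A *chain* is a function on paths of the form

$$g(i_1,\dots,i_r)=u^T\Delta_{i_1}A\Delta_{i_2}\cdots A\Delta_{i_r}v,$$

where $u,v,A$ are deterministic, possibly complex, and of norm at most 1. A *mixture of mass $M$* is an integral of chains against a complex measure of total variation at most $M$. For instance, $h_r$ is a bounded multiple of a chain with $A=\operatorname{diag}(I,0)$. Write $U[f]$ for the average of $f$ over all paths of the relevant length.

LEMMA 5.1. *We have $a^T\widehat\beta=f_0+\sum_{r=1}^KU[f_r]$, where $f_0=a^T\{I-(I-\Sigma)^K\}\beta$. For a constant $z_0>1$, the kernel $f_r-(-1)^{r-1}h_r$ is a mixture of mass $Cz_0^{-K}\rho_1^{-r/4}$. Moreover,*

$$\widehat V=n\sum_{r,r'=1}^K\ \sum_{P,P'}w(P,P')\frac{f_r(P)f_{r'}(P')}{(n)_r(n)_{r'}}, \tag{15}$$

*where $w=1$ if the paths $P,P'$ meet, and $w=1-(n)_r(n)_{r'}/(n)_{r+r'}=O(K^2/n)$ otherwise.*

PROOF. Let $\Lambda=\operatorname{diag}(\Sigma,0)$ and $R=I-\Lambda$. The update (3) multiplies the vector $(\Sigma^{1/2}(b-\beta),-1)$ by $I-\Lambda W_iW_i^T=R-\Lambda\Delta_i$. With $u=(\Sigma^{-1/2}a,0)$ and $v=-(\Sigma^{1/2}\beta,1)$, therefore,

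$$a^T(b_I-\beta)=u^T(R-\Lambda\Delta_{i_1})\cdots(R-\Lambda\Delta_{i_K})v.$$

Expand and average over $I$. Any fixed $r$ positions of $I$ form a uniform path. The terms with $r$ factors $\Delta$ thus give $U[f_r]$, where $f_r$ is the coefficient of $z^{K-r}$ in

$$(-1)^ru^TA(z)\Delta_{i_1}\cdots A(z)\Delta_{i_r}(I-zR)^{-1}v,$$

and $A(z)=\operatorname{diag}\big(\Sigma\{I-z(I-\Sigma)\}^{-1},0\big)$.

On $|z|=z_0$ we have $\|A(z)\|\le\max_{\kappa\le\lambda\le1}\lambda/\{1-z_0(1-\lambda)\}$, which tends to 1 as $z_0\downarrow1$. Choose $z_0$ so close to 1 that $z_0(1-\kappa)<1$ and $z_0\|A(z)\|\le\rho_1^{-1/4}$ on this circle. The only singularity inside is the simple pole at 1 in the last coordinate of $(I-zR)^{-1}v$. In Cauchy's formula this pole contributes $(-1)^{r-1}h_r$, and the circle contributes a mixture of the stated mass.

Apply the same expansion to disjoint $I,J$. The terms with $r=0$ or $r'=0$ cancel against those in $(a^T\widehat\beta)^2$, leaving (15). □

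We next bound moments of chains. Consider $q$ paths of lengths $r_1,\dots,r_q\le K$, and call their $N=\sum r_l$ positions *slots*. Their *pattern* is the partition of the slots according to sample index. Its blocks are *vertices*, and consecutive slots of a path form an *edge*. A vertex with one slot makes every expectation below vanish, so we discard such patterns.

A vertex is *plain* if it has two slots and is joined to each neighbor by exactly two edges. All other vertices, and their slots, are *special*. Parallel edges belong to different paths, since paths do not repeat indices. Hence adjacent plain slots have adjacent partners, and if a plain slot ends a path then so does its partner. It follows that a path with no special slot has a *twin*: a second path through the same vertices, in the same or reverse order, the two meeting no other path.

The *value* of a pattern is the supremum of

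$$\Big|\prod_{E\in\pi}\mathbb E\prod_{l\in E}g_l(P_l)\Big| \tag{16}$$

over chains $g_l$ and partitions $\pi$ of $\{1,\dots,q\}$. If the pattern has $k$ vertices, its *weight* is its value times $n^{q/2}(n)_k/\prod_l(n)_{r_l}$.

LEMMA 5.2. *Fix the lengths, and let $q\le2\log^7n$. The patterns with $t$ special slots have total weight at most*

$$\rho_1^{N/2}(\log n)^{C(t+q)}n^{-t/160}.$$

*For $q=2$ and $t=0$, the total weight is at most $C\rho_1^{N/2}$.*

PROOF. The expression in (16) is a contraction of tensors along the edges. A vertex with $d$ slots carries a tensor with $2d$ legs, namely a tensor product of moments $\mathbb E\Delta^{\otimes d_E}$ with $\sum_Ed_E=d$. First contract the legs at the ends of paths with the corresponding vectors $u,v$.

Suppose $\ell$ legs of a vertex are free and the rest have been contracted with vectors of norm at most 1. We claim that the resulting tensor satisfies

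$$\|T\|_F\le(Cd)^{2d}n^{\ell/4}. \tag{17}$$

Expanding the centering writes the original tensor as a signed sum of $2^d$ tensors $\mathbb E\bigotimes_{s\le d}(W^{(s)}\otimes W^{(s)})$, where each $W^{(s)}$ has the law of $W$. Introduce an independent copy of this family, marked by primes. The squared norm of each contracted term is the expectation of a product of $2d$ factors. A free leg gives $\langle W^{(s)},W'^{(s)}\rangle$, whose $L^{2d}$ norm is at most $(Cd)^2\sqrt n$ by (14). A contracted leg gives a product of two independent linear forms, with norm at most $(Cd)^2$. Hölder's inequality proves (17).

Now order the vertices, and regard each tensor as a map from the legs leading to earlier vertices to the legs leading to later ones. Applying these maps in turn bounds the contraction by the product of their operator norms. The matrices on the edges have norm at most 1 and do not affect this bound. We use three estimates.

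- Every operator norm is at most the bound in (17).
- If exactly one leg is incoming, contract it with a unit vector and apply (17). This gains a factor $n^{-1/4}$.
- Call a plain vertex with four edges *regular*. If one of its two neighbors is earlier and the other later, its map is either zero or $H\mapsto\mathbb E\Delta H\Delta$. By (14), its norm is at most $\rho_1n=\rho_1n^{\ell/4}$.

Each maximal string of regular vertices joins two distinct nonregular vertices. Order the nonregular vertices at random, and place each string monotonically between its ends. The third estimate then applies to every regular vertex.

A special vertex $x$ with two slots has a neighbor $y$ joined to it by a single edge. This neighbor is not regular. No string joins $x$ to $y$, because the path using the single edge would then contain a cycle. With strings suppressed, $x$ has at most three other neighbors. With probability at least $1/20$, $y$ precedes $x$ and those others follow it. Hence some ordering gains $n^{-1/4}$ at a fraction at least $1/20$ of the special two-slot vertices.

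There are $N-q$ edges, so the factors $n^{\ell/4}$ multiply to $n^{(N-q)/2}$. Also $\prod_l(n)_{r_l}\ge n^N/2$. Before the gains just found, the power of $n$ in the weight is therefore

$$n^{k-N/2}=\prod_{\text{vertices}}n^{1-d/2}.$$

A vertex with $d\ge3$ contributes at most $n^{-d/6}$. Every slot of a nonregular plain vertex ends a path, so at most $t+2q$ slots are nonregular. Since $d\le q$, the weight is at most

$$2(Cq)^{2(t+2q)}\rho_1^{(N-t-2q)/2}n^{-t/160}.$$

It remains to count patterns. The special slots and their partition can be chosen in at most $N^{2t}$ ways. Removing them leaves at most $t+q$ runs of plain slots. Each run is matched to another in the same or reverse order, which gives at most $(2N)^{t+q}$ choices. As $N\le qK$ and $\rho_1\ge1/2$, the first assertion follows. For $q=2$ and $t=0$ there are at most two patterns. □

The next lemma is a version of the method of cumulants [Saulis and Statulevičius (1991)].

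LEMMA 5.3. *Let $q_0$ be an even integer nearest $\log^7n$. Suppose $T$ has mean 0, variance 1 and $|\operatorname{cum}_qT|\le n^{-cq}$ for $3\le q\le q_0$. Then $\mathbb P(|T|>x)=2\bar\Phi(x)\{1+o(1)\}$ uniformly for $0\le x\le3\sqrt{\log n}$.*

PROOF. Let $p(t)=\sum_{q=3}^{q_0}(it)^q\operatorname{cum}_qT/q!$ and $\psi(t)=e^{-t^2/2+p(t)}$. The functions $\psi(t)$ and $\mathbb Ee^{itT}$ have the same Taylor coefficients through order $q_0$. Cauchy's estimate on $|t|=\sqrt{q_0}$ bounds the $k$th coefficient of $\psi$ by $2e^{q_0/2}q_0^{-k/2}$. The remainder of the characteristic function after order $q_0-1$ is at most $|t|^{q_0}\mathbb ET^{q_0}/q_0!$. Hence

$$|\mathbb Ee^{itT}-\psi(t)|\le Ce^{-q_0/2}\qquad\text{for real }|t|\le\sqrt{q_0}/e.$$

Since $e^{p(t)}$ is bounded on the disc $|t|\le n^c$, on the preceding range it equals $1+\sum_{k=1}^{k_0}a_k(it)^k+O(n^{-6})$, with $k_0$ fixed and $a_k=O(n^{-c})$.

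Add to $T$ an independent centered normal variable with standard deviation $s=\log^{-2}n$. By Fourier inversion, the density of the sum is the $N(0,1+s^2)$ density, plus its first $k_0$ derivatives with coefficients $O(n^{-c})$, plus a uniform error $O(n^{-6})$. Integrating over $[-x,x]$ gives the asserted tail estimate for the sum, uniformly for $x\le3.1\sqrt{\log n}$. The added variable exceeds $4\log^{-3/2}n$ in absolute value with probability $O(n^{-8})$. A shift of that size changes $\bar\Phi(x)$ by a factor $1+o(1)$. □

PROOF OF THEOREM 3.1. Chains have mean zero, so the bias is at most $C(1-\kappa)^K\le n^{-2}$. Averages of chains of different lengths are orthogonal. By Lemma 5.2 with $q=2$, a mixture $f$ of length $r$ and mass $M$ satisfies

$$n\mathbb E|U[f]|^2\le CM^2\rho_1^r.$$

Lemma 5.1 now gives $V\le C$ and $V=\sum_rn\mathbb EU[h_r]^2+o(1)$. In the last sum, patterns with special slots contribute $o(1)$. The twin patterns of length $r$ contribute $V_r\,n^r/(n)_r$. This proves part 1.

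By (2), $\mathbb E(ZZ^T-I)^2\preceq CmI$. Also $\mathbb E\varepsilon^2ZZ^T\preceq CI$. Thus $V_r\le C(Cm/n)^{r-1}$, which gives part 2.

In part 3, $h_r$ is uncorrelated with its reversal for $r\ge2$, and $\mathbb E(ZZ^T-I)^2=(m+1)I$. Hence $V_r=\sigma^2a^T\Sigma^{-1}a\,\{(m+1)/n\}^{r-1}$. Sum over $r$. □

PROOF OF THEOREM 3.2. Let $T=\sqrt n\sum_rU[f_r]$ and $3\le q\le q_0$. Expand $\operatorname{cum}_qT$ over lengths and patterns. A joint cumulant vanishes if its pattern contains twins, since they are independent of the remaining paths. So every path has a special slot, and $t\ge q$.

A joint cumulant of chains is a combination of products as in (16), with coefficients of total absolute value at most $q^{2q}$. The masses of the kernels multiply to at most $C^q\rho_1^{-N/4}$. By Lemma 5.2,

$$|\operatorname{cum}_qT|\le(CKq^2)^q\sum_{t\ge q}(\log n)^{C(t+q)}n^{-t/160}\le n^{-q/200}.$$

By (A4) and Theorem 3.1, $V\ge v_0/2$. Therefore Lemma 5.3 applies to $T/\sqrt V$.

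Next fix an even $q$ and expand $\mathbb E(\widehat V-V)^q$ using (15). Each term involves $2q$ paths arranged in $q$ couples, with the product for each couple centered. The term vanishes if some couple meets no other path. Otherwise it is a signed sum of $2^q$ products as in (16).

In a nonvanishing term, consider a couple with no special slot. Each of its paths has a twin, and the two are not twins of each other. They are therefore disjoint, and their coefficient $w$ is $O(K^2/n)$. There are at least $(q-t)_+$ such couples. Hence

$$\mathbb E(\widehat V-V)^q\le(CK^2)^q\sum_{t\ge0}(\log n)^{C(t+2q)}n^{-t/160}\Big(\frac{CK^2}{n}\Big)^{(q-t)_+}\le n^{-q/200}.$$

Markov's inequality with $q=1200$ proves the first assertion. The second follows because the bias is at most $n^{-2}$ and $n^{-3}=o(\bar\Phi(x))$ on the stated range. □

PROOF OF PROPOSITION 3.3. We use color coding [Alon, Yuster and Zwick (1995)]. Draw $2K$ disjoint batches of size $k=\lfloor n/2K\rfloor$ at random. Let $F_j$ be the affine map obtained by averaging (3) over batch $j$. For $S\subset\{1,\dots,K\}$, compute

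$$b(\varnothing)=0,\qquad b(S)=|S|^{-1}\sum_{j\in S}F_j\big(b(S\setminus\{j\})\big).$$

Then $\widetilde\beta=b(\{1,\dots,K\})$ averages $b_I$ over paths using one index from each of these batches. Compute $\widetilde\beta'$ likewise from the other $K$ batches. The cost is $2^Kn^{O(1)}$.

Given the data, $a^T\widetilde\beta$ and $(a^T\widetilde\beta)(a^T\widetilde\beta')$ are unbiased for the two averages required. In the expansion of $a^T\widetilde\beta$, the symmetrized kernel $f_r$ is averaged over $\binom Krk^r$ sets in place of $\binom nr$. Its values on distinct sets are orthogonal, so its variance increases by a factor at most $(3e)^r$. Unconditionally, $\widetilde\beta$ and $\widetilde\beta'$ are independent. Both random quantities therefore have second moments $e^{O(K)}=n^{O(1)}$. Average polynomially many repetitions and apply Chebyshev's inequality. □

PROOF OF THEOREM 4.1. Condition on $\mathcal D_1$. Since $m<n$ and $\alpha\ge1/n$, we have $z_{\alpha/2m}\le2\sqrt{\log n}$. Theorem 3.2 and a union bound give part 1. They also show that, with probability tending to 1, $0<\widehat V_j\le C$ and $|\widehat\beta_j-\beta_j|\le2(\widehat V_j\log n/n)^{1/2}$ for all $j$. This gives part 2. If $D\subset\widehat S$, the projection on $X_{\widehat S}$ equals the projection on all the variables, so part 3 follows from part 1. □

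PROOF OF THEOREM 4.2. We construct null and alternative priors whose data distributions are close in total variation.

Give the statistician $\lceil n\mathbb P(\xi=x)+n^{2/3}\rceil$ observations with $\xi=x$, for each possible $x$. The original sample can be simulated from these with probability tending to 1. We may thus work with $n'=n+O(n^{2/3})$ observations having deterministic scales. Put $\Xi=\operatorname{diag}(\xi_i)$ and $\omega_*=1/\nu<\gamma$.

*Step 1: A positive definite family.* For an $n'\times n'$ matrix $\mathcal G$, let

$$\Pi(\omega)=\Xi^{-1}-\omega I+\frac{\omega}{\gamma-\omega}\mathcal G.$$

This is an analogue of the Bethe Hessian of Saade, Krzakala and Zdeborová (2014). First take $\mathcal G=GG^T/n'$, where $G$ is an $n'\times(m-1)$ standard Gaussian matrix.

We use Gordon's inequality [Gordon (1988); Thrampoulidis, Oymak and Hassibi (2015)] in the following form. For continuous $F$, real $y$ and independent standard Gaussian vectors $g\in\mathbb R^{m-1}$ and $h\in\mathbb R^{n'}$,

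$$\mathbb P\Big(\min_{\|v\|=1}\{\|G^Tv\|+F(v)\}<y\Big)\le2\,\mathbb P\Big(\min_{\|v\|=1}\{\|g\|-h^Tv+F(v)\}\le y\Big).$$

Fix $0<\omega\le\omega_*$, and put $t=\omega/(\gamma-\omega)$ and $s=\omega/\sqrt\gamma$. For unit $v$,

$$v^T\Pi(\omega)v\ge v^T\Xi^{-1}v+2s\|G^Tv\|/\sqrt{n'}-s^2/t-\omega.$$

Replace $\|G^Tv\|$ by $\|g\|-h^Tv$ and complete the square. Since $s^2(1+1/t)=\omega$, the right side becomes

$$\big\|\Xi^{-1/2}\big(v-s\,\Xi h/\sqrt{n'}\big)\big\|^2+o_P(1).$$

The vector subtracted from $v$ has norm tending to $s\sqrt\nu\le(\gamma\nu)^{-1/2}<1$. Put $c_0=\{1-(\gamma\nu)^{-1/2}\}^2/\max\xi$. Gordon's inequality, a finite net and the bound $\|G\|=O_P(\sqrt n)$ give

$$\Pi(\omega)\succeq\{c_0-o_P(1)\}I\quad\text{uniformly on }[0,\omega_*]. \tag{18}$$

Fix an open rectangle $\mathcal O\supset[0,\omega_*]$ in $\mathbb C$, symmetric about the real axis. Take it so small that $\|\Pi(\omega)^{-1}\|\le4/c_0$ on $\mathcal O$ whenever

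$$\|\mathcal G\|\le(2+\sqrt\gamma)^2\quad\text{and}\quad\Pi(\omega)\succeq(c_0/2)I\ \text{ on }[0,\omega_*]. \tag{19}$$

*Step 2: Extrapolation weights.* Map $\mathcal O$ conformally onto the unit disc by $\zeta$, with $\zeta(0)=0$ and $\zeta'(0)>0$. By symmetry, $\zeta$ is real and increasing on the real segment. Let $\zeta_*=\zeta(\omega_*)$, and fix a small $\lambda>0$ with $2\lambda<\min(\zeta_*,1-\zeta_*)$. Put

$$J=\lfloor\log n/\{20\log(2e/\lambda)\}\rfloor.$$

Choose $\omega_1,\dots,\omega_J$ with images equally spaced from $\lambda$ to $2\lambda$. Let $\ell_j$ be the Lagrange weights for evaluation at $\zeta_*$. Then

$$\sum_j\ell_j=1,\qquad\sum_j|\ell_j|\le(2e/\lambda)^J\le n^{1/20}.$$

For a bounded analytic matrix function $F$ on $\mathcal O$, Hermite's remainder formula gives

$$\Big\|F(\omega_*)-\sum_j\ell_jF(\omega_j)\Big\|\le C\Big(\frac{\zeta_*}{1-2\lambda}\Big)^J\sup\|F\|\le Cn^{-c_1}\sup\|F\|, \tag{20}$$

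for some $0<c_1\le1/20$. By decreasing $\lambda$, we can make $\theta=\max_{i,j}\omega_j\xi_i$ as small a constant as we wish.

*Step 3: The prior on the design.* Let $\tau=n^{-1/8}$ and $u_j=(\tau,\bar u_j)\in\mathbb R^m$. Define

$$\phi_j(\xi)=\frac{\omega_j\xi}{1-\omega_j\xi},\qquad\Gamma_\xi^{-1}=I+\sum_j\phi_j(\xi)u_ju_j^T.$$

Give $(\bar u_1,\dots,\bar u_J)$ the density proportional to

$$\prod_{i\le n'}(\det\Gamma_{\xi_i})^{1/2}\exp\Big\{-\frac{n'}2\sum_j(\gamma-\omega_j)\|\bar u_j\|^2\Big\}. \tag{21}$$

We claim that their Gram matrix $Q$ satisfies

$$\mathbb P(\|Q-I\|_F>n^{-1/5})\to0. \tag{22}$$

Its density is proportional to $\exp\{n'\Psi(Q)/2\}$, where

$$\Psi(Q)=\gamma'\log\det Q-\frac1{n'}\sum_i\log\det(C_i+Q-I)-\sum_j(\gamma-\omega_j)Q_{jj}.$$

Here $\gamma'=(m-J-2)/n'$ and $C_i=\operatorname{diag}_j\{1/(\omega_j\xi_i)\}+\tau^2\mathbf 1\mathbf 1^T$. Differentiation gives $\|\nabla\Psi(I)\|_F=O(Jn^{-1/4})$.

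Write $Q=I+H$, let $\mu_k$ be the eigenvalues of $H$, and put $L(x)=x-\log(1+x)$. The first term of $\Psi$ has first-order Taylor remainder $-\gamma'\sum_kL(\mu_k)$. For the second term, note that $C_i\succeq\theta^{-1}I$ and that $\operatorname{tr}(AHAH)$ is increasing in $A\succeq0$. Comparing second derivatives along the segment from $0$ to $H$ bounds the remainder of $-\log\det(C_i+H)$ by $\sum_kL(\theta\mu_k)$. By convexity this is at most $\theta\sum_kL(\mu_k)$. For $\theta<\min(1,\gamma)/2$, it follows that

$$\Psi(I+H)-\Psi(I)\le CJn^{-1/4}\|H\|_F-c\min(\|H\|_F,\|H\|_F^2).$$

On $\|H\|_F\le1/n$ the same difference is at least $-C/n$. The dimension is at most $J^2$, so integration bounds the probability in (22) by $\exp\{O(\log^3n)-cn^{3/5}\}$. This proves the claim.

On the event $\|Q-I\|_F\le n^{-1/5}$, we have $(1-C\theta)I\preceq\Gamma_\xi\preceq I$. Moreover, with errors in Euclidean norm,

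$$\Gamma_\xi u_j=(1-\omega_j\xi)u_j+O(n^{-1/5}),\qquad\Sigma u_j=(1-\nu\omega_j)u_j+O(n^{-1/5}). \tag{23}$$

*Step 4: The hypotheses.* Under the null, take $b_\xi=0$. Under the alternative, take

$$b_\xi=\eta\sum_j\ell_j\frac{1-\nu\omega_j}{1-\omega_j\xi}\,u_j,\qquad\eta=n^{-3/8+c_1/2}.$$

For small $\theta$, both priors give $\mathcal P_\delta$ probability tending to 1. The null has $\beta=0$. Under the alternative, $\beta=\Sigma^{-1}\mathbb E(\xi\Gamma_\xi b_\xi)$. By (23), with prior probability tending to 1,

$$\beta=\eta\sum_j\ell_ju_j+O(\eta n^{-3/20}),\qquad\beta_1=\{1+o(1)\}\,n^{-1/2+c_1/2}. \tag{24}$$

*Step 5: The hypotheses cannot be distinguished.* Let $\mathbf x$ be the matrix with rows $X_i^T/\sqrt{\xi_i}$. Write $x_1$ for its first column and $\bar{\mathbf x}$ for the rest, and now set $\mathcal G=\bar{\mathbf x}\bar{\mathbf x}^T/n'$. The law of $\mathbf x$ is the same under both hypotheses.

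There are finitely many scales, and $\|\Gamma_\xi-I\|\le C\theta$. We can therefore couple $\bar{\mathbf x}$ with $G$ so that $\|\mathcal G-GG^T/n'\|\le C\theta$ with probability tending to 1. For small $\theta$, (18) then implies (19). Also $\|x_1\|\le C\sqrt n$ with probability tending to 1. Condition on a design with these properties.

The determinants in (21) cancel those in the likelihood. Given $\mathbf x$, the $\bar u_j$ are thus independent Gaussian vectors. With $D_j=\operatorname{diag}_i\{\phi_j(\xi_i)\}$, the density of $\bar u_j$ is proportional to

$$\exp\big\{-\tfrac12\|D_j^{1/2}(\tau x_1+\bar{\mathbf x}\bar u_j)\|^2-\tfrac12n'(\gamma-\omega_j)\|\bar u_j\|^2\big\}.$$

Hence $\mathbf xu_j$ has covariance at most $\mathcal G/(\gamma-\omega_j)$ and mean $\tau\{I+\mathcal GD_j/(\gamma-\omega_j)\}^{-1}x_1$. Since $D_j(I-\omega_j\Xi)=\omega_j\Xi$,

$$(I-\omega_j\Xi)^{-1}\,\mathbb E(\mathbf xu_j\mid\mathbf x)=\tau\,\Xi^{-1}\Pi(\omega_j)^{-1}x_1.$$

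Under the alternative, the response vector given $\mathbf x$ is therefore $N(\mu,I+M)$, where $M\succeq0$ and

$$\mu=\eta\tau\,\Xi^{-1/2}\sum_j\ell_j(1-\nu\omega_j)\Pi(\omega_j)^{-1}x_1,\qquad\|M\|_F\le C\sqrt n\,\eta^2\sum_j\ell_j^2\le Cn^{-1/10}.$$

The function $(1-\nu\omega)\Pi(\omega)^{-1}$ is bounded and analytic on $\mathcal O$, and it vanishes at $\omega_*$. By (20),

$$\|\mu\|\le C\eta\tau n^{1/2-c_1}=Cn^{-c_1/2}.$$

Under the null, the response is $N(0,I)$. The conditional Kullback–Leibler divergence is at most $\|\mu\|^2/2+\|M\|_F^2/4$, which tends to zero. Hence so does the total variation distance between the two mixtures. With (24), this proves the theorem for any $c<c_1/2$. □

**6. Discussion.** Cleaning at the parametric rate does not require a correct model or a screened set of size $o(n)$. It is enough that the effective dimension stay below a fraction less than 1 of the sample size, and this condition cannot be relaxed in general. Scale mixtures show that $d_*$, rather than the number of variables, determines the limit.

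Several questions remain. We have not treated the critical case $d_*/n\to1$, and local sharpness is proved only at finite scale mixtures of normals. The exponent in the running time depends on the constants in the assumptions, and our error bounds say little about moderate samples. It may also be possible to replace Bonferroni's correction by a calibration adapted to the correlations, as in Chernozhukov et al. (2026) for sample means.

Finally, the coefficients being tested refer to the screened set. They agree with those of the full projection when screening retains its support. If cancellation hides a variable from the screen, the intervals remain valid for the smaller projection, but cleaning cannot recover that variable.

## REFERENCES

Alon, N., Yuster, R. and Zwick, U. (1995). Color-coding. *J. ACM* **42** 844–856.

Buja, A. et al. (2019). Models as approximations I: Consequences illustrated with linear regression. *Statist. Sci.* **34** 523–544.

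Cattaneo, M. D., Jansson, M. and Newey, W. K. (2018). Inference in linear regression models with many covariates and heteroscedasticity. *J. Amer. Statist. Assoc.* **113** 1350–1361.

Chang, W., Kuchibhotla, A. K. and Rinaldo, A. (2023). Inference for projection parameters in linear regression: Beyond $d=o(n^{1/2})$. Preprint.

Chen, X., Liu, L. and Mukherjee, R. (2024). Method-of-moments inference for GLMs and doubly robust functionals under proportional asymptotics. Preprint.

Chernozhukov, V., Chetverikov, D., Kato, K. and Koike, Y. (2026). Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474.

Gordon, Y. (1988). On Milman's inequality and random subspaces which escape through a mesh in $\mathbb R^n$. In *Geometric Aspects of Functional Analysis*. Springer.

Hopkins, S. B. and Steurer, D. (2017). Efficient Bayesian estimation from few samples: Community detection and related problems. In *Proc. FOCS*.

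Kong, W. and Valiant, G. (2018). Estimating learnability in the sublinear data regime. In *Proc. NeurIPS*.

Kuchibhotla, A. K., Rinaldo, A. and Wasserman, L. (2020). Berry–Esseen bounds for projection parameters and partial correlations with increasing dimension. Preprint.

Lin, L., Su, F., Mou, W., Ding, P. and Wainwright, M. J. (2024). When is it worthwhile to jackknife? Breaking the quadratic barrier for Z-estimators. Preprint.

Liu, L. and Li, C. (2023). New $\sqrt n$-consistent, numerically stable higher-order influence function estimators. Preprint.

Liu, L., Mukherjee, R., Newey, W. K. and Robins, J. M. (2017). Semiparametric efficient empirical higher order influence function estimators. Preprint.

Rinaldo, A., Wasserman, L. and G'Sell, M. (2019). Bootstrapping and sample splitting for high-dimensional, assumption-lean inference. *Ann. Statist.* **47** 3438–3469.

Robins, J., Li, L., Tchetgen Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. In *Probability and Statistics: Essays in Honor of David A. Freedman*. IMS.

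Saade, A., Krzakala, F. and Zdeborová, L. (2014). Spectral clustering of graphs with the Bethe Hessian. In *Proc. NeurIPS*.

Saulis, L. and Statulevičius, V. A. (1991). *Limit Theorems for Large Deviations*. Kluwer.

Thrampoulidis, C., Oymak, S. and Hassibi, B. (2015). Regularized linear regression: A precise analysis of the estimation error. In *Proc. COLT*.

Wang, Q. and Lindsay, B. G. (2014). Variance estimation of a general U-statistic with application to cross-validation. *Statist. Sinica* **24** 1117–1141.

Wasserman, L. and Roeder, K. (2009). High-dimensional variable selection. *Ann. Statist.* **37** 2178–2201.
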